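\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\np}{\nabla^\perp}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\wind}{wind}

\begin{document}

\title[Leray's problem in periodic channels]{Non-solvability of Leray's problem and non-uniqueness of steady flows with large fluxes in two-dimensional periodic channels}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Leray's problem for the steady Navier--Stokes system can have no solution in a plane channel with no-slip walls at rest and no external force. The channel has a straight inlet and a periodic outlet. Apart from an arbitrarily small bump, it is a strip from which small discs are removed in an arbitrarily thin layer along one wall. Such a channel exists for every sufficiently large flux. The outlet carries exactly one flow with its own period, and this flow is close to the Poiseuille flow. Nevertheless, no steady flow connects it to the Poiseuille flow in the inlet. We also show that the Liouville theorem fails in the periodic outlet. The main step is the construction of an asymmetric layered medium with spatially growing steady modes, which make the Fredholm index of the linearized problem negative.
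\end{abstract}

\keywords{Leray's problem, Poiseuille flows, steady Navier--Stokes system, two-dimensional, periodic channel, Fredholm index}
\subjclass[2020]{35Q30, 76D05, 76D03, 35B27, 47A53}
\maketitle

\section{Introduction and Main Results}

Consider the steady Navier--Stokes system
\begin{equation}\label{NS}
-\Delta u+u\cdot\nabla u+\nabla p=0,\qquad \dv u=0
\end{equation}
in an unbounded plane channel $\Omega$, together with the conditions
\begin{equation}\label{BC}
u=0\ \text{ on }\partial\Omega,\qquad \int_{\Omega\cap\{x=\mathrm{const}\}}u_1\,dy=\Phi>0 .
\end{equation}
In the strip $S=\R\times(-1,1)$ this problem is solved by the Poiseuille flow
\[
U^0=\tfrac34\Phi(1-y^2)\,e_1 .
\]
Leray's problem asks for a solution which tends, at each end of the channel, to the fully developed flow of that end. For a straight end this is the Poiseuille flow. For an end with periodically changing cross-section it is a flow having the period of the walls. We refer to \cite{Galdi} for the classical problem and to \cite{NP,BY} for periodic geometries.

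Amick \cite{Amick} solved the classical problem for small flux. Ladyzhenskaya and Solonnikov \cite{LS} found, for every flux, a solution whose Dirichlet integral is uniformly bounded on pieces of unit length. They obtained its convergence at infinity only for small flux. For large flux, convergence would follow from a Liouville theorem stating that the fully developed flow is the only bounded flow in the limiting channel.

Several results support such a theorem. Rabier \cite{R1,R2} inverted the linearization at the Poiseuille flow under a symmetry assumption or a restriction on the flux. Sha, Wang and Xie \cite{SWX1} proved uniform structural stability in periodic strips at large flux, and uniqueness under a bound on the vertical velocity. Galdi, Gazzola, Korobkov, Ren and Sperone \cite{GGKRS} extended an argument of McLeod \cite[Chapter 10]{HM} and obtained local uniqueness in $S$ for every flux. In a round pipe, bounded axisymmetric flows without backflow are Hagen--Poiseuille flows \cite{SWX2}. In the opposite direction, it is shown in \cite{GGKRS} that the linearization may fail to be injective when moving walls produce flow reversal. We know of no earlier plane channel with walls at rest and no force in which the steady Leray problem is unsolvable.

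In this paper we construct such channels. Let $\kappa\ge0$ be a smooth function on $[-1,1]$ and let $1/\eps$ be a large integer. Divide $S$ into the squares $Q$ of the grid $\eps\mathbb Z^2$. If the center $z=(z_1,z_2)$ of a square satisfies $\kappa(z_2)>0$, let $D_z$ be the closed disc with center $z$ and radius
\begin{equation}\label{radius}
r_z=\eps e^{-\Lambda_z},\qquad \Lambda_z=\frac{4\pi}{\eps^2\kappa(z_2)} .
\end{equation}
Let $\mathcal D$ be the Fr\'echet space of smooth functions on $\R$ supported in $[-3,-2]$. For small $h\in\mathcal D$ set
\[
S_\eps=S\setminus\bigcup_z D_z,\qquad
\Omega_h=\{(x,y):-1+h(x)<y<1\}\setminus\bigcup_{z_1>0}D_z .
\]
Thus $S_\eps$ is a smooth $\eps$-periodic channel. The channel $\Omega_h$ agrees with $S$ for $x<-3$ and with $S_\eps$ for $x>0$. We write $\Sigma_t=(t,t+1)\times(-1,1)$ and extend all velocity fields by zero into the discs.

Our first result is the following.

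\begin{theorem}\label{thm1}
For every $\delta\in(0,1)$ there is $\Phi_0$ with the following property. For every $\Phi\ge\Phi_0$ there is a nonnegative $\kappa\in C_c^\infty(-1,-1+\delta)$ such that, for all sufficiently small $\eps$, these statements hold.

$(1)$ The problem \eqref{NS}--\eqref{BC} in $S_\eps$ has exactly one $\eps$-periodic solution $U^\eps$. It satisfies $\|U^\eps-U^0\|_{L^2(\Sigma_0)}\le C\delta\Phi$ with an absolute constant $C$.

$(2)$ For every $h$ in a residual subset of a neighborhood of $0$ in $\mathcal D$, the problem \eqref{NS}--\eqref{BC} in $\Omega_h$ has no solution with
\begin{equation}\label{limits}
\lim_{t\to-\infty}\|u-U^0\|_{H^1(\Sigma_t)}=0,\qquad
\lim_{t\to+\infty}\|u-U^\eps\|_{H^1(\Sigma_t)}=0 .
\end{equation}
\end{theorem}

\begin{remark}
No smallness, symmetry or rate of convergence is imposed on $u$. By local regularity, uniform convergence at the two ends implies \eqref{limits}. By $(1)$, there is no other $\eps$-periodic flow to which $u$ could converge downstream.
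\end{remark}

\begin{remark}
The discs lie within distance $\delta$ of the lower wall, and their area per unit length is exponentially small in $\eps^{-2}$. The bump $h$ can be taken arbitrarily small in $C^\infty$. Bounded solutions in $\Omega_h$ do exist, by the construction of \cite{LS} recalled in Section \ref{sec-nonunique}. The theorem says that none of them has the expected limits.
\end{remark}

The second result shows that global uniqueness fails in the periodic channel itself.

\begin{theorem}\label{thm2}
Let $\delta$, $\Phi$ and $\kappa$ be as in Theorem \ref{thm1}. For all sufficiently small $\eps$, the problem \eqref{NS}--\eqref{BC} in $S_\eps$ has a smooth bounded solution different from $U^\eps$.
\end{theorem}

\begin{remark}
These theorems do not settle the classical problem with two straight ends, nor the Liouville conjecture in $S$. Our channels are infinitely connected and depend on the flux. The theorems do show that neither statement can hold for all channels close to $S$ in the sense described above. The flow $U^\eps$ is nondegenerate (Proposition \ref{index}), so local uniqueness of the limit flows does not imply solvability.
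\end{remark}

The proof has three parts. As $\eps\to0$ the discs produce the Brinkman term $\kappa u$, as in \cite{CM,Allaire}; see \cite{JLP} for quantitative results. We first construct $\kappa$ for which the Brinkman shear flow has steady perturbations growing slowly downstream. The medium consists of many identical layers, each without reflection symmetry. Across one layer a long wave of growth rate $\lambda$ is multiplied by $1+c\lambda^2+O(\lambda^3)$ with $c\ne0$. The absence of a linear term is akin to the vanishing of the first inertial correction to Darcy's law \cite{MA}. Many layers then force a root with $\arg\lambda$ near $\pm\pi/4$. Next we use McLeod's multiplier to count all growing modes, and deduce that the linearization in $\Omega_h$ has negative index. Finally, transversality shows that a generic bump leaves no solution at all. A variation of the wall does not directly control the adjoint pressure, a difficulty known from \cite{OZ,CKL}. We overcome it with the method of Henry \cite{Henry}.

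Section \ref{sec-stream} introduces the stream function and a winding number for the Brinkman system. This number is computed in Section \ref{sec-ode} and is identified with a Fredholm index in Section \ref{sec-index}. Theorems \ref{thm1} and \ref{thm2} are proved in Sections \ref{sec-nonlinear} and \ref{sec-nonunique}. The appendix contains two elementary lemmas and two classical theorems that we quote.

\section{Stream function formulation and the linearized problem}\label{sec-stream}

\subsection{Stream function formulation}
Let $\Omega$ be one of $S$, $S_\eps$, $\Omega_h$. A solution is a field in $H^1_{\rm loc}(\overline\Omega)$ which satisfies \eqref{BC} and satisfies \eqref{NS} weakly. It is smooth up to the boundary. We write $u=\np\psi=(\psi_y,-\psi_x)$. Then $\psi=0$ on the lower wall, $\psi=\Phi$ on the upper wall, $\psi$ is constant on each disc, and
\[
\Delta^2\psi-u\cdot\nabla\Delta\psi=0\quad\text{in }\Omega .
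\]
Let $V(\Omega)$ consist of the $H^2$ functions $\varphi$ which vanish with their gradient on the two walls and are constant on each disc. We identify $\varphi$ with $v=\np\varphi$. Then $V(\Omega)$ is the space of solenoidal fields in $H^1_0(\Omega)$, with the norm $\|\nabla v\|_{L^2}=\|\Delta\varphi\|_{L^2}$.

A smooth function $\theta(x)$ is called \emph{adapted} if it is constant on the middle half of every interval $(j\eps,(j+1)\eps)$. In that case $\theta\varphi$ is again constant on each disc. All cutoffs in $x$ below are adapted. Finally, put
\[
\cB_av=\dv(a\otimes v+v\otimes a).
\]
For solenoidal $a$ and $v$ this equals $a\cdot\nabla v+v\cdot\nabla a$.

\subsection{Linearized Brinkman system}
Let $\kappa\ge0$ be smooth on the closure of a bounded interval $I$, and define $U=U_\kappa$ by
\[
-U''+\kappa U=1\ \text{ in }I,\qquad U=0\ \text{ on }\partial I .
\]
Then $U>0$ in $I$ and $U'\ne0$ on $\partial I$. Since $U''\ge-1$, we have $|U'|\le|I|$. For $R>0$, the field $RUe_1$ solves the Brinkman system
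\begin{equation}\label{Brinkman}
-\Delta u+\kappa u+u\cdot\nabla u+\nabla p=0,\qquad\dv u=0
\end{equation}
in $\R\times I$. Its flux is $R\int_IU$. A stream function $\phi(y)e^{ikx}$ solves the linearized system exactly when
\begin{equation}\label{OS}
A(k)\phi=\lambda B(k)\phi,\qquad\phi\in H_0^2(I),
\end{equation}
with $\lambda=ikR$. Here
\begin{align*}
A(k)\phi&=\phi''''-2k^2\phi''+k^4\phi-(\kappa\phi')'+k^2\kappa\phi,\\
B(k)\phi&=(U\phi'-U'\phi)'-k^2U\phi .
\end{align*}
We treat $k\in\R$ and $\lambda\in\mathbb C$ as independent parameters. The operator $T(k)=A(k)^{-1}B(k)$ is compact on $H_0^2(I)$, and is even and norm-continuous in $k$. For imaginary $\lambda$,
\begin{equation}\label{tail}
\begin{gathered}
|\Re\,\lambda\langle B(k)\phi,\phi\rangle|\le|\lambda|\,\|U'\|_\infty\|\phi\|_{L^2}\|\phi'\|_{L^2},\\
\langle A(k)\phi,\phi\rangle\ge|k|^3\|\phi\|_{L^2}\|\phi'\|_{L^2}.
\end{gathered}
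\end{equation}
Hence $1-\lambda T(k)$ is invertible if $\lambda\in i\R$ and $|\lambda||I|<|k|^3$.

\subsection{The winding number}
A norm-continuous loop of invertible operators of the form identity plus compact has a winding number. It is the winding number of the determinant of a close finite-dimensional approximation. It is homotopy invariant and additive under products and direct sums, and the loops $1+XY$ and $1+YX$ have the same winding number. For $1-\lambda T$ on a positively oriented contour, it counts with multiplicity the enclosed points at which invertibility fails.

Call $(\kappa,R)$ \emph{nonresonant} if $1-ikR\,T(k)$ is invertible for all $k\in\R$. In that case choose $k_1$ with $k_1^2>R|I|$. Let $W(\kappa,R)$ be the winding number of the loop which consists of
\begin{equation}\label{loop}
\begin{aligned}
&1-ikR\,T(k),&&k\text{ from }-k_1\text{ to }k_1,\\
&1-i\sigma T(k_1),&&\sigma\text{ from }k_1R\text{ to }-k_1R .
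\end{aligned}
\end{equation}
By \eqref{tail}, it does not depend on $k_1$.

\section{Analysis on the linearized Brinkman system}\label{sec-ode}

The aim of this section is the following proposition.

\begin{pro}\label{mainode}
For every $\delta\in(0,1)$ there is $\Phi_0$ such that for every $\Phi\ge\Phi_0$ there is a nonnegative $\kappa\in C_c^\infty(-1,-1+\delta)$ with these properties. On $I=(-1,1)$, with $R=\Phi/\int_IU_\kappa$, the pair $(\kappa,R)$ is nonresonant,
\[
W(\kappa,R)\le-2,\qquad\text{and}\qquad\|RU_\kappa e_1-U^0\|_{L^\infty}\le C\delta\Phi .
\]
\end{pro}

\subsection{The case with large parameters}
We use McLeod's multiplier $\bar\phi/U$, see \cite{HM,GGKRS}. The resulting form is positive when $\kappa=0$. In general it still confines the roots to a bounded set.

\begin{lemma}\label{large}
Given $\kappa$, there is $M$ such that, for all $t\in[0,1]$, the problem \eqref{OS} with coefficient $t\kappa$ has only the zero solution whenever $\Re\lambda\ge0$ and $\max\{|\lambda|,|k|\}\ge M$. For $t=0$ it has only the zero solution whenever $\Re\lambda\ge0$.
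\end{lemma}

\begin{proof}
Let $U=U_{t\kappa}$ and let $\phi\neq0$ be a solution. Uniformly in $t$, the function $U$ is bounded in $C^4$ and comparable to the distance from $\partial I$. The quotient $\eta=\phi/U$ is smooth on $\bar I$ and vanishes on $\partial I$. We have $B(k)\phi=(U^2\eta')'-k^2U^2\eta$, and $\phi''=2U'\eta'$ on $\partial I$. Set
\[
\mathcal I=\int_IU^2\big(|\eta'|^2+k^2|\eta|^2\big),\qquad
\mathcal E=\int_IU\big(|\eta''|^2+2k^2|\eta'|^2+k^4|\eta|^2\big).
\]
Multiply \eqref{OS} by $\bar\eta$, integrate by parts, take real parts, and use $-U''=1-t\kappa U$. This gives
\begin{align*}
-(\Re\lambda)\mathcal I={}&\mathcal E+\int_I\big(2|\eta'|^2+k^2|\eta|^2\big)+\sum_{\partial I}|U'||\eta'|^2\\
&-t\int_I\kappa U|\eta'|^2+\frac12\int_I\big(U''''-t(\kappa U')'\big)|\eta|^2 .
\end{align*}
If $t=0$, the second line vanishes and we have a contradiction.

For general $t$ and every $\rho>0$, we have
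\[
U\le\rho+C_\rho U^2,\qquad\|\eta\|_{L^\infty}\le\rho\|\eta'\|_{L^2}+C_\rho\|U\eta'\|_{L^2}.
\]
Therefore
\begin{equation}\label{coercive}
\mathcal E+\int_I|\eta'|^2\le C\mathcal I .
\end{equation}
Since $\mathcal E\ge ck^2\mathcal I$, it follows that $|k|\le C$.

Suppose that there are solutions with $|\lambda_n|\to\infty$, normalized by $\mathcal I=1$. We may assume $t_n\to t$ and $k_n\to k$. By \eqref{coercive}, a subsequence of $\eta_n$ converges weakly in $H^1_0$ and strongly in $H^1_{\rm loc}$ to some $\eta$. The weight $U^2$ vanishes on $\partial I$, so $\eta$ still has $\mathcal I=1$. Dividing \eqref{OS} by $\lambda_n$, we obtain $(U^2\eta')'=k^2U^2\eta$ in the limit. Testing with $\bar\eta$ gives $\mathcal I=0$, a contradiction.
\end{proof}

\subsection{Growing modes in a layered medium}
Call $\lambda$ a \emph{root} if \eqref{OS} has a nonzero solution for $k=0$.

\begin{pro}\label{growing}
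On every bounded interval $I$ there is a nonnegative $\kappa\in C_c^\infty(I)$ which has a nonreal root with $\Re\lambda>0$ and no root on the imaginary axis.
\end{pro}

\begin{proof}
Translating or dilating the interval, or multiplying $U$ by a positive constant, multiplies all roots by a positive number. So we are free to choose the interval and to normalize $U$ by $-U''+\kappa U=g$ with any $g>0$. For $k=0$, one integration turns \eqref{OS} into
\begin{equation}\label{third}
\phi'''-\kappa\phi'-\lambda(U\phi'-U'\phi)=\varpi,
\end{equation}
where $\varpi$ is a constant. The proof is divided into four steps.

\emph{Step 1. An asymmetric layer.} Let $\langle\cdot\rangle$ denote the mean of a $2\pi$-periodic function. Define $P>0$ by
\[
P^{5/3}=3+\sin y+\tfrac12\sin2y .
\]
Then
\[
\langle P^2P'^3\rangle=(\tfrac35)^3\langle(\cos y+\cos2y)^3\rangle=(\tfrac35)^3\cdot\tfrac34>0 .
\]
For large $g$ the function $\kappa_p=(g+P'')/P$ is positive. The operator $\mathcal A=-\partial_y^2+\kappa_p$ on periodic functions is self-adjoint, and
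\[
\mathcal AP=g,\qquad\|\mathcal A^{-1}\|_{L^2\to L^2}=O(g^{-1}).
\]
Let $w_1=\mathcal A^{-1}P'$. Writing $\mathcal A=g/P-(\partial_y^2-P''/P)$, we find
\[
w_1=g^{-1}PP'+g^{-2}P(2P'P''+PP''')+O(g^{-3})\quad\text{in }L^2 .
\]
Consequently
\[
\langle P^2w_1\rangle=-2g^{-2}\langle P^3P'P''\rangle+O(g^{-3})=3g^{-2}\langle P^2P'^3\rangle+O(g^{-3}).
\]
Fix $g$ so large that $\langle P^2w_1\rangle\ne0$.

\emph{Step 2. The Floquet multiplier of one layer.} Take $U=P$ and $\kappa=\kappa_p$ in \eqref{third}. Let $\cM(\lambda)$ be the monodromy matrix acting on $(\phi,\phi',\phi'',\varpi)\in\mathbb C^4$. It preserves $\varpi$. At $\lambda=0$, its eigenvalues on the hyperplane $\varpi=0$ are $1$, which corresponds to $\phi=1$, and the two multipliers $\mu_+>1>\mu_->0$ of the equation $w''=\kappa_pw$. These eigenvalues are simple. For small $\lambda$ there is therefore an analytic basis $e_+,e_-,e_0,e_*$ such that the first three vectors have $\varpi=0$, the last has $\varpi=1$, and
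\[
\cM e_\pm=\mu_\pm e_\pm,\qquad\cM e_0=\mu e_0,\qquad\cM e_*=e_*+m e_0 .
\]
At $\lambda=0$ we take $e_0=(1,0,0,0)$. The solution belonging to $e_*$ then has $\phi'=-P/g$, so that $m(0)=-2\pi\langle P\rangle/g\ne0$.

Expand $\mu=1+\mu_1\lambda+\mu_2\lambda^2+\cdots$, and expand the solution belonging to $e_0$ as $\phi=1+\lambda\phi_1+\lambda^2\phi_2+\cdots$. It satisfies
\[
-\phi'''+\kappa_p\phi'=\lambda(P'\phi-P\phi'),\qquad\phi(y+2\pi)=\mu\phi(y).
\]
At first order $\phi_1'$ is periodic, so $\phi_1'=w_1$. Hence
\[
\mu_1=2\pi\langle w_1\rangle=2\pi g^{-1}\langle P\mathcal Aw_1\rangle=2\pi g^{-1}\langle PP'\rangle=0 .
\]
Thus $\phi_1$ is periodic. At second order $\phi_2'$ is periodic and $\mathcal A\phi_2'=P'\phi_1-Pw_1$. It follows that
\begin{equation}\label{mu2}
\mu_2=2\pi g^{-1}\langle PP'\phi_1-P^2w_1\rangle=-3\pi g^{-1}\langle P^2w_1\rangle\ne0 .
\end{equation}

\emph{Step 3. A stack of $N$ layers.} Let $\kappa=\kappa_p$ on $[0,2\pi N]$. Cut $\kappa_p$ off smoothly to zero in two short adjacent intervals, in a way independent of $N$. Continue $P$ beyond $[0,2\pi N]$ as a solution $U$ of $-U''+\kappa U=g$. If the two intervals are short enough, $U$ stays positive on them. Further out $U$ is a concave parabola, so it has a first zero on each side. Let $I_N$ be the interval between these two zeros.

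The solutions of \eqref{third} with $\phi=\phi'=0$ at the left end of $I_N$ form a plane. Let $l(\lambda)\in\bigwedge^2\mathbb C^4$ be the wedge product of the data at $y=0$ of an analytic basis of this plane. Define $r(\lambda)$ in the same way from the right end, using the data at $y=2\pi N$. Neither depends on $N$. The number $\lambda$ is a root exactly when
\[
\Delta_N(\lambda):=(\cM(\lambda)^Nl(\lambda))\wedge r(\lambda)=0 .
\]

We claim that, at $\lambda=0$,
\begin{equation}\label{transversal}
l\wedge e_-\wedge e_0\ne0,\qquad e_+\wedge e_0\wedge r\ne0 .
\end{equation}
Suppose a solution satisfies the left boundary conditions and has its data in the span of $e_-$ and $e_0$. Continue the medium periodically to $+\infty$. Then $w=\phi'$ solves $w''=\kappa w$, vanishes at the left end and decays at $+\infty$. Hence $w=0$, and so $\phi=0$. This proves the first assertion, and the second is symmetric.

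By the first assertion, the coefficient $\alpha$ of $e_+\wedge e_*$ in $l(0)$ is not zero. Now put $\lambda=s/\sqrt N$. Locally uniformly in $s\in\mathbb C$ we have $\mu^N\to e^{\mu_2s^2}$. Moreover $\cM^Ne_*=e_*+m\sum_{j<N}\mu^je_0$. Therefore, locally uniformly in $s$,
\[
\frac{\Delta_N(s/\sqrt N)}{N\mu_+(s/\sqrt N)^N}\longrightarrow
\alpha\,m(0)\,\frac{e^{\mu_2s^2}-1}{\mu_2s^2}\;(e_+\wedge e_0\wedge r)\big|_{\lambda=0}.
\]
By \eqref{mu2} and \eqref{transversal}, the limit is not identically zero. It vanishes at $s=e^{i\pi/4}(2\pi/|\mu_2|)^{1/2}$. Hurwitz's theorem gives a nonreal root with positive real part for large $N$. Fix such an $N$.

\emph{Step 4. Removal of imaginary roots.} Replace $\kappa$ by $t\kappa$. The roots are the zeros of a shooting determinant $\Delta(\lambda,t)$, which is entire in $\lambda$ and analytic in $t$ near $[0,1]$. It satisfies $\Delta(0,t)\ne0$. Let $Z$ be the set of $t\in[0,1]$ for which some pair $\pm\lambda$ are both roots. As the coefficients are real, $Z$ contains every $t$ which has an imaginary root. By Lemma \ref{large}, every such pair satisfies $|\lambda|<M$, and $0\notin Z$.

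Given $t_0$, choose a circle of radius at least $M$, centered at $0$, which carries no zero of $\Delta(\cdot,t_0)$. Let $\lambda_j(t)$ be the enclosed zeros. Near $t_0$, the set $Z$ is the zero set of the analytic function $\prod_j\Delta(-\lambda_j(t),t)$. So the accumulation points of $Z$ form an open and closed subset of $[0,1]$ which does not contain $0$. Hence $Z$ is finite. The root found in Step 3 persists for $t$ near $1$, and it suffices to choose such a $t$ outside $Z$.
\end{proof}

\subsection{The winding number for large flux}

\begin{lemma}\label{winding}
$(1)$ The pair $(0,R)$ is nonresonant and $W(0,R)=0$ for every $R>0$.

$(2)$ If $\kappa$ is as in Proposition \ref{growing}, there is $R_0$ such that $(\kappa,R)$ is nonresonant and $W(\kappa,R)\le-2$ for all $R\ge R_0$.
\end{lemma}

\begin{proof}
The loop \eqref{loop} is the image under $(\lambda,k)\mapsto1-\lambda T(k)$ of a loop in the convex set $\mathcal C=\{\Re\lambda\ge0,\ k\ge0\}$. If $\kappa=0$, the operator is invertible on all of $\mathcal C$ by Lemma \ref{large}. This proves $(1)$.

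In case $(2)$ there are no imaginary roots. By compactness, the operator is invertible for $\lambda\in[-iM,iM]$ and $0\le k\le M/R_0$ if $R_0$ is large. It is also invertible on
\[
\mathcal C_M=\{(\lambda,k)\in\mathcal C:\max\{|\lambda|,k\}\ge M\}.
\]
This gives nonresonance for $R\ge R_0$.

Take $k_1\ge M$. The part of the loop with $\lambda=ikR\in[-iM,iM]$ can be pushed down to $k=0$. What remains is a path in $\mathcal C_M$ from $(iM,0)$ to $(-iM,0)$. The set $\mathcal C_M$ retracts radially onto a topological disc, so it is simply connected. We may therefore replace this path by the half circle $|\lambda|=M$, $\Re\lambda\ge0$, $k=0$. The new loop runs clockwise around the half disc. Hence $-W(\kappa,R)$ is the number of roots with positive real part. There is at least one conjugate pair of them.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mainode}]
Let
\[
I_1=(-1,-1+\tfrac\delta3),\qquad J=[-1+\tfrac\delta3,-1+\tfrac{2\delta}3],\qquad I_2=(-1+\tfrac{2\delta}3,1).
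\]
Take $\kappa_1$ from Proposition \ref{growing} on $I_1$, and let $\Phi_0$ be the number $R_0$ of Lemma \ref{winding}. Let $\beta\ge0$ be smooth and positive exactly in the interior of $J$. Put $\kappa_n=\kappa_1+n\beta$ on $(-1,1)$, and mark the associated objects by the index $n$.

By monotone convergence of quadratic forms, $U_n\to U_\infty$ in $H_0^1$. Here $U_\infty$ is $U_{\kappa_1}$ on $I_1$, zero on $J$, and the parabolic profile on $I_2$. Since $\int U_\infty\le2/3$, we have $R_n\to R_\infty\ge\Phi\ge R_0$. Also $\|R_\infty U_\infty e_1-U^0\|_{L^\infty}\le C\delta\Phi$.

The compact operators $B_n(k):H_0^2\to H^{-2}$ converge in norm, locally uniformly in $k$. The operators $A_n(k)^{-1}:H^{-2}\to H_0^2$ are uniformly bounded. For $k\ne0$, the penalty $nk^2\int\beta|\phi|^2$ makes them converge strongly to the inverse of the form restricted to
\[
H_\infty=\{\phi\in H_0^2:\phi=0\text{ on }J\}=H_0^2(I_1)\oplus H_0^2(I_2).
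\]
For $k$ and $k'$ in a compact subset of $\R\setminus\{0\}$, the forms of $A_n(k)$ and $A_n(k')$ differ by a factor $1+O(|k-k'|)$, uniformly in $n$. So the strong convergence is locally uniform in $k\ne0$. It follows that $kT_n(k)$ converges in norm, uniformly for bounded $k$. Near $k=0$ the factor $k$ suffices for this.

The limit has its range in $H_\infty$. On $H_\infty$ it is the direct sum of the operators for $\kappa_1$ on $I_1$ and for $0$ on $I_2$. One value of $k_1$ serves for all large $n$ in \eqref{loop}. Hence, for large $n$, the pair $(\kappa_n,R_n)$ is nonresonant and
\[
W(\kappa_n,R_n)=W(\kappa_1,R_\infty)+W(0,R_\infty)\le-2 .
\]
We take $\kappa=\kappa_n$ with $n$ large.
\end{proof}

\section{The linearized problem in the perforated channel}\label{sec-index}

From now on $\Phi$, $\kappa$ and $R$ are fixed as in Proposition \ref{mainode}. Put $U^+=RU_\kappa e_1=\np\Psi^+$, with $\Psi^+(-1)=0$. In this section the constants may depend on $\Phi$ and $\kappa$, but not on $\eps$. We use the operator $\Pi$ of Lemma \ref{cell}, which makes a function constant on every disc.

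\subsection{The periodic flow}

\begin{lemma}\label{periodic}
For small $\eps$, the problem \eqref{NS}--\eqref{BC} in $S_\eps$ has exactly one $\eps$-periodic solution $U^\eps=\np\Psi^\eps$. It satisfies
\[
\|U^\eps\|_{H^1(\Sigma_0)}\le C,\qquad\|U^\eps-U^+\|_{L^2(\Sigma_0)}\le C\eps^{1/2}.
\]
\end{lemma}

\begin{proof}
All norms and integrals are taken over $\Sigma_0$. Let $b(a,v,w)=\int(a\cdot\nabla v)\cdot w$ for $\eps$-periodic solenoidal fields vanishing on the walls. Denote the average in $x$ by a bar. Then $\bar a=\bar a_1(y)e_1$, so $b(\bar a,v,\bar w)=0$. The inequalities of Poincar\'e and Ladyzhenskaya give $\|a-\bar a\|_{L^4}\le C\eps^{1/2}\|\nabla a\|_{L^2}$. Hence
\begin{equation}\label{trilinear}
|b(a,v,w)|\le C\eps^{1/2}\|\nabla a\|_{L^2}\|\nabla v\|_{L^2}\|\nabla w\|_{L^2}.
\end{equation}

Let $a=\np\Pi\Psi^+$. By Lemma \ref{cell}, $\|\nabla a\|_{L^2}\le C$ and $\|a-U^+\|_{L^2}\le C\eps$. Every periodic solution has the form $a+w$, where $w=\np\varphi$ has zero flux and vanishes on the walls and the discs. For such $w$,
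\[
\int\Delta\varphi\,\Delta\Psi^++\kappa\nabla\varphi\cdot\nabla\Psi^+=R\int\varphi_y=0 .
\]
So Lemma \ref{cell} gives $|\int\nabla a:\nabla w|\le C\eps\|\nabla w\|_{L^2}$. Testing the equation with $w$, we obtain
\[
\|\nabla w\|_{L^2}^2=-\int\nabla a:\nabla w-b(a+w,a,w)\le C\eps^{1/2}(1+\|\nabla w\|_{L^2})\|\nabla w\|_{L^2}.
\]
Thus $\|\nabla w\|_{L^2}\le C\eps^{1/2}$, and the Galerkin method yields a solution. If $d$ is the difference of two solutions and $u$ is one of them, then
\[
\|\nabla d\|_{L^2}^2=-b(d,u,d)\le C\eps^{1/2}\|\nabla d\|_{L^2}^2
\]
by \eqref{trilinear}. Hence $d=0$.
\end{proof}

This lemma and Proposition \ref{mainode} prove part $(1)$ of Theorem \ref{thm1}.

\subsection{The index}
To treat both theorems together, we consider the system
\begin{equation}\label{aux}
-\Delta u+K1_{\{x<-4\}}u+u\cdot\nabla u+\nabla p=f,\qquad\dv u=0,
\end{equation}
where either $K=0$ or $K=4+\Phi^2$. Let $U^-=R_KU_Ke_1=\np\Psi^-$ be the shear flow of flux $\Phi$ for the constant coefficient $K$, with $\Psi^-(-1)=0$. If $K=0$, then $U^-=U^0$. If $K=4+\Phi^2$, the explicit profile gives
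\begin{equation}\label{damped}
|\partial_yU^-|\le\Phi\sqrt K\le K .
\end{equation}
In both cases $(K,R_K)$ is nonresonant and $W(K,R_K)=0$. For $K=0$ this is Lemma \ref{winding}. In the other case we have $\langle A(k)\phi,\phi\rangle\ge K(\|\phi'\|_{L^2}^2+k^2\|\phi\|_{L^2}^2)$. By \eqref{damped} and the first line of \eqref{tail}, the loop then stays invertible when $R_K$ is decreased to zero.

Let $\theta(x)$ be a fixed smooth function equal to $0$ for $x\le-1$ and to $1$ for $x\ge0$. Put
\[
\Psi_b=(1-\theta)\Psi^-+\theta\Psi^\eps,\qquad a_\eps=\np\Psi_b,
\]
and define the operators
\begin{align*}
\cL_\eps&=-\Delta+K1_{\{x<-4\}}+\cB_{a_\eps}:&&V(\Omega_0)\to V(\Omega_0)^*,\\
\cL_\eps^+&=-\Delta+\cB_{U^\eps}:&&V(S_\eps)\to V(S_\eps)^*,\\
\cL^-&=-\Delta+K+\cB_{U^-}:&&V(S)\to V(S)^*.
\end{align*}

\begin{pro}\label{index}
For small $\eps$, the operators $\cL_\eps^+$ and $\cL^-$ are invertible, and $\cL_\eps$ is a Fredholm operator of index $W(\kappa,R)\le-2$.
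\end{pro}

\begin{proof}
We repeatedly use the fact that, for bounded operators $X$ and $Y$, the operators $1+XY$ and $1+YX$ are Fredholm or invertible simultaneously and have the same index. The proof has three steps.

\emph{Step 1. The Brinkman operator.} Let $a$ be defined like $a_\eps$, with $\Psi^+$ in place of $\Psi^\eps$, and let $\tilde\kappa=1_{\{x>0\}}\kappa$. Consider
\[
\cL_0=-\Delta+\tilde\kappa+K1_{\{x<-4\}}+\cB_a:V(S)\to V(S)^*.
\]
Let $\cG_0:H^{-1}(S)\to V(S)$ be the solution operator of the Stokes system. It suffices to study
\[
1+\cG_0\big(\tilde\kappa+K1_{\{x<-4\}}+\cB_a\big)\quad\text{on }L^2(S)^2 .
\]
Since $\cG_0$ maps $L^2$ into $H^2$, duality shows that $\cG_0$ and $\cG_0\dv$, composed on the right with multiplication by a bounded function of compact support, are compact on $L^2$. Up to a compact term, our operator is therefore
\[
\mathfrak a_-(D)1_{\{x<0\}}+\mathfrak a_+(D)1_{\{x>0\}} .
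\]
Here $\mathfrak a_+(D)=1+\cG_0(\kappa+\cB_{U^+})$ and $\mathfrak a_-(D)=1+\cG_0(K+\cB_{U^-})$ are Fourier multipliers in $x$, whose symbols act on $L^2(-1,1)^2$.

Put $E_k\phi=(\phi',-ik\phi)$ and $\cG_\kappa(k)=E_kA(k)^{-1}E_k^*$. Then
\[
\mathfrak a_+(k)=\big(1+\cG_0(k)\kappa\big)\big(1+\cG_\kappa(k)\cB_{U^+}(k)\big).
\]
In each factor the second term is compact and continuous in $k$. By the energy estimate its norm is $O(|k|^{-1})$ at infinity. The first factor is invertible, and replacing $\kappa$ by $t\kappa$ deforms it to the identity. For the second factor we use
\[
A(k)^{-1}E_k^*\cB_{U^+}(k)E_k=-ikR\,T(k).
\]
Hence $\mathfrak a_+(k)$ is invertible for all $k$, and $\wind\mathfrak a_+=W(\kappa,R)$. In the same way $\mathfrak a_-(k)$ is invertible and $\wind\mathfrak a_-=0$. So $\cL^-$ and $-\Delta+\kappa+\cB_{U^+}$ are invertible. By Theorem \ref{GK}, $\cL_0$ is Fredholm of index $W(\kappa,R)$.

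\emph{Step 2. Convergence of the solution operators.} Let $\cG_\eps$ be the Stokes solution operator in $\Omega_0$. Let $\cG$ be the solution operator of $-\Delta+\tilde\kappa$ on $V(S)$. Both are symmetric, and they are uniformly bounded from $H^{-1}(\R^2)$ to $H^1(\R^2)$.

For $f_1,f_2\in L^2$, write $\cG_\eps f_1=\np\psi$ and $\cG f_2=\np\varphi$. Elliptic regularity in $S$ gives $\|\varphi\|_{H^3}\le C\|f_2\|_{L^2}$. We sum Lemma \ref{cell} over the squares, taking $\Pi\varphi=\varphi$ for $x<0$. With errors bounded by $C\eps\|f_1\|_{L^2}\|f_2\|_{L^2}$, we obtain
\[
(f_2,\cG_\eps f_1)=\int\Delta\psi\Delta\varphi+\tilde\kappa\nabla\psi\cdot\nabla\varphi
\approx\int\Delta\psi\,\Delta\Pi\varphi=(f_1,\np\Pi\varphi)\approx(f_1,\cG f_2).
\]
Thus $\|\cG_\eps-\cG\|_{L^2\to L^2}\le C\eps$. By interpolation,
\begin{equation}\label{green}
\|\cG_\eps-\cG\|_{H^{-3/4}(\R^2)\to H^{3/4}(\R^2)}\le C\eps^{1/4}.
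\end{equation}

\emph{Step 3. Conclusion.} Multiplication maps $H^{3/4}(\R^2)\times H^{3/4}(\R^2)$ into $H^{1/4}(\R^2)$. Summing over unit blocks, we see that the norm of $\cB_a:H^{3/4}\to H^{-3/4}$ is controlled by the uniformly local $H^{3/4}$ norm of $a$. By Lemma \ref{periodic} and interpolation, $a_\eps\to a$ in that norm. Together with \eqref{green}, this gives
\[
1+\cG_\eps\big(K1_{\{x<-4\}}+\cB_{a_\eps}\big)\longrightarrow1+\cG\big(K1_{\{x<-4\}}+\cB_a\big)
\]
in the operator norm of $H^{3/4}(\R^2)^2$. These operators have the Fredholm properties of $\cL_\eps$ and $\cL_0$, respectively. The assertion on $\cL_\eps$ follows from the stability of the index. The same argument in $S_\eps$ shows that $\cL_\eps^+$ is invertible.
\end{proof}

\section{The nonlinear problem}\label{sec-nonlinear}

Fix $\eps$ so small that the preceding results hold for both values of $K$. Constants may now depend on $\eps$. The map
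\[
\Theta_h(x,y)=\big(x,\ y+\tfrac12(1-y)h(x)\big)
\]
sends $\Omega_0$ onto $\Omega_h$ and is the identity outside $-3\le x\le-2$. For a function $\zeta$ on $\Omega_0$ we write $\zeta_h=\zeta\circ\Theta_h^{-1}$.

\subsection{Convergent solutions have finite energy}

\begin{lemma}\label{decay}
Let $f\in V(\Omega_h)^*$, and let $u=\np\psi$ be a weak solution of \eqref{aux} and \eqref{BC} in $\Omega_h$. Suppose that $u$ tends to $U^-$ and $U^\eps$ in the sense of \eqref{limits}. Then $\psi-(\Psi_b)_h\in V(\Omega_h)$.
\end{lemma}

\begin{proof}
We treat the right end. The left end is handled in the same way with $\cL^-$. Let $v=u-U^\eps=\np\varphi$. For large $T$ the norms $\|v\|_{L^4(\Sigma_t)}$, $t\ge T$, are uniformly small. So the operator
\[
\tilde\cL w=\cL_\eps^+w+\dv\big(1_{\{x>T\}}v\otimes w\big)
\]
is invertible from $V(S_\eps)$ to its dual. Let $\theta_T$ be an adapted cutoff equal to $0$ for $x<T$ and to $1$ for $x>T+1$. Then $w=\np(\theta_T\varphi)$ is uniformly locally in $H^1$. It satisfies $\tilde\cL w=\tilde f$ against compactly supported test fields, for some $\tilde f\in V(S_\eps)^*$.

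Let $0<\sigma\le1$ be an adapted weight which equals $1$ on $[-N,N]$, decays exponentially, and satisfies $|\sigma'|+|\sigma''|\le C\nu\sigma$. Here $\nu>0$ is small and $C$ is independent of $N$ and $\nu$. Then $w_\sigma=\np(\sigma\theta_T\varphi)\in V(S_\eps)$. Test the equation with $\np(\sigma\zeta)$, where $\zeta\in V(S_\eps)$ has compact support, and move $\sigma$ onto $\theta_T\varphi$. Every commutator term contains $\sigma'$ or $\sigma''$. Therefore
\[
\|w_\sigma\|_V\le C\|\tilde\cL w_\sigma\|_{V^*}\le C\|\tilde f\|_{V^*}+C\nu\|w_\sigma\|_V .
\]
Fix $\nu$ small and let $N\to\infty$. This gives $w\in V(S_\eps)$.
\end{proof}

\subsection{Non-existence for a generic bump}

\begin{proof}[Proof of part $(2)$ of Theorem \ref{thm1}]
Take $K=0$ and $f=0$, and write $V=V(\Omega_0)$. The proof is divided into five steps.

\emph{Step 1. The equation on a fixed domain.} For $\varphi\in V$ let $\psi=(\Psi_b+\varphi)_h$ and $u=\np\psi$. Define $F(\varphi,h)\in V^*$ by
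\[
\langle F(\varphi,h),\zeta\rangle=\int\Delta\psi\,\Delta\zeta_h+(u\cdot\nabla u)\cdot\np\zeta_h
\]
for compactly supported $\zeta$. Since $\Psi_b$ solves the equation outside a bounded set, this functional extends to $V$. The map $F$ is smooth in $\varphi\in V$ and in $h$, for small $h\in C^2$. By Lemma \ref{decay}, every solution satisfying \eqref{limits} gives a zero of $F$.

We have $D_\varphi F(0,0)=\cL_\eps$. Hence $D_\varphi F(0,h)$ is Fredholm of the same index for $h$ in a small $C^2$ ball. From now on $h\in\mathcal D$ lies in this ball. The difference $D_\varphi F(\varphi,h)-D_\varphi F(0,h)$ is an operator $\cB_v$ with $v\in H^1$, and it is compact. So $D_\varphi F(\varphi,h)$ is always Fredholm of index at most $-2$.

At a zero of $F$, this derivative corresponds to the linearized operator $\cL$ in $\Omega_h$. With the summation convention,
\begin{align*}
\cL\zeta&=\Delta^2\zeta-u\cdot\nabla\Delta\zeta-\np\zeta\cdot\nabla\Delta\psi,\\
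\cL^*\chi&=\Delta^2\chi+u\cdot\nabla\Delta\chi+2\,\partial_iu_j\,\partial_i\partial_j\chi .
\end{align*}

\emph{Step 2. Variations of the wall.} For an open interval $J\subset(-3,-2)$, let $\Gamma_J$ be the arc of the lower wall of $\Omega_h$ above $J$. Let $V_J\supset V$ be defined like $V$, except that the normal derivative is left free on $J\times\{-1\}$. The formula for $F$ also defines a smooth map into $V_J^*$. By Green's formula, its zeros are the solutions with $\Delta\psi=0$ on $\Gamma_J$. Likewise, for $\chi\in V$, the formula
\[
\langle F^*(\varphi,h)\chi,\zeta\rangle=\int\Delta\chi_h\,\Delta\zeta_h+(u\cdot\nabla v+v\cdot\nabla u)\cdot\np\chi_h,\qquad v=\np\zeta_h,
\]
defines a smooth map into $V_J^*$. It vanishes exactly when $\cL^*\chi_h=0$ and $\Delta\chi_h=0$ on $\Gamma_J$. Below we write $\chi$ for $\chi_h$.

For a variation $(\dot\varphi,\dot\chi,\dot h)$ with $\dot h\in C_c^\infty(-3,-2)$, put $\xi=(\frac12(1-y)\dot h)_h$ and introduce the Eulerian derivatives
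\[
\psi'=\dot\varphi_h-\xi\psi_y,\qquad\chi'=\dot\chi_h-\xi\chi_y .
\]
On the lower wall $\nabla^2\psi=\Delta\psi\;n\otimes n$, where $n$ is the outer normal, and the same holds for $\chi$. So on this wall
\begin{equation}\label{data}
\psi'=\chi'=0,\qquad\partial_n\psi'=-\dot h\,n_2\Delta\psi,\qquad\partial_n\chi'=-\dot h\,n_2\Delta\chi .
\end{equation}
On the rest of the boundary $\psi'$ and $\chi'$ satisfy the conditions defining $V$. At a zero of $F$, the chain rule shows that $DF(\dot\varphi,\dot h)$ corresponds to $\cL\psi'$. All solutions of the linear equations below are smooth up to the wall, by elliptic regularity.

\emph{Step 3. Generically the wall shear does not vanish on an arc.} Fix $J$, and let $(\varphi,h)$ be a zero of $F$ as a map into $V_J^*$. The derivative in $\varphi$ becomes Fredholm after restriction to $V^*$. So it has a finite-dimensional kernel and closed range.

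Suppose $\partial_y\Delta\psi$ vanished on all of $\Gamma_J$. Then all Cauchy data of $\psi$ would vanish there, and the extension of $\psi$ by zero across $\Gamma_J$ would be smooth. Theorem \ref{UC} would give $\psi=0$, contrary to $\Phi>0$. So there is an interval $J'\Subset J$ such that $\partial_y\Delta\psi\ne0$ on $\overline{\Gamma_{J'}}$.

Let $\dot h\in C_c^\infty(J')$, and suppose that $DF(\dot\varphi,\dot h)=0$ in $V_J^*$ for some $\dot\varphi$. By \eqref{data} we have $\psi'\in V(\Omega_h)$. Moreover
\[
\cL\psi'=0,\qquad\Delta\psi'+\dot h\,\partial_y\Delta\psi=0\ \text{ on }\Gamma_J .
\]
The kernel of $\cL$ is finite-dimensional, and $\psi'$ determines $\dot h$. So these $\dot h$ form a finite-dimensional space. Thus $D_hF$ has infinite rank modulo the range of $D_\varphi F$. By Lemma \ref{transv}, only for a meager set of $h$ is there a zero of $F$ with $\Delta\psi=0$ on $\Gamma_J$.

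\emph{Step 4. The same holds for adjoint solutions.} Consider the map
\[
(\varphi,\chi,h)\mapsto\big(F(\varphi,h),\ F^*(\varphi,h)\chi\big)\in V^*\times V_J^*
\]
at a zero with $\chi\ne0$. After restriction to $V^*\times V^*$, its derivative in $(\varphi,\chi)$ is triangular with Fredholm diagonal. So this derivative has a finite-dimensional kernel and closed range. As before, Theorem \ref{UC} gives an interval $J'\Subset J$ with $\partial_y\Delta\chi\ne0$ on $\overline{\Gamma_{J'}}$.

Let $\mathcal N$ be the space of triples $(\dot\varphi,\dot\chi,\dot h)$ in the kernel of the full derivative with $\dot h\in C_c^\infty(J')$. For such a triple $\cL\psi'=0$, and $\chi'\in V(\Omega_h)$ by \eqref{data}. With $u'=\np\psi'$, we also have
\begin{equation}\label{adjvar}
\begin{aligned}
\cL^*\chi'&=-u'\cdot\nabla\Delta\chi-2\,\partial_iu'_j\,\partial_i\partial_j\chi&&\text{in }\Omega_h,\\
\Delta\chi'&=-\dot h\,\partial_y\Delta\chi&&\text{on }\Gamma_J .
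\end{aligned}
\end{equation}
Pass to the subspace of finite codimension in $\mathcal N$ on which $\psi'$ and $\chi'$ are $L^2$-orthogonal to the kernels of $\cL$ and $\cL^*$, respectively. On this subspace, the Fredholm property and \eqref{data} give
\[
\|\psi'\|_{H^2}\le C\|\dot h\|_{H^{1/2}},\qquad\|\chi'\|_{H^2}\le C\|\psi'\|_{H^2}.
\]
Near $\Gamma_J$, the right side of the first equation in \eqref{adjvar} is bounded in $L^2$ by $C\|\psi'\|_{H^2}$. Local regularity for the Dirichlet problem then bounds $\chi'$ in $H^4$ near $\Gamma_{J'}$. The second equation in \eqref{adjvar} now yields
\[
\|\dot h\|_{H^{3/2}}\le C\|\Delta\chi'\|_{H^{3/2}(\Gamma_{J'})}\le C\|\dot h\|_{H^{1/2}} .
\]
By Rellich's theorem, $\mathcal N$ is finite-dimensional. Hence Lemma \ref{transv} applies again. Only for a meager set of $h$ is there a zero of $F$ with a nonzero $\chi\in\ker\cL^*$ such that $\Delta\chi=0$ on $\Gamma_J$.

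\emph{Step 5. Conclusion.} Discard the meager sets of Steps 3 and 4 for all intervals $J$ with rational endpoints. Let $(\varphi,h)$ be a zero of $F$ with $h$ not discarded, and suppose that $\chi\in V$ annihilates the range of $DF(\varphi,h)$. Then $\cL^*\chi=0$. By \eqref{data} and Green's formula,
\[
0=\langle D_hF\,\dot h,\chi\rangle=\int_{-3}^{-2}\dot h(x)\,(\Delta\psi\,\Delta\chi)(x,-1+h(x))\,dx
\]
for all $\dot h\in C_c^\infty(-3,-2)$. By Step 3, $\Delta\psi$ has no zero on some rational arc. So $\Delta\chi$ vanishes on that arc, and $\chi=0$ by Step 4.

Hence the range of $D_hF$ covers the cokernel of $D_\varphi F$. The index is negative, so this cokernel has larger dimension than the kernel. By Lemma \ref{transv}, the remaining $h$ for which $F(\cdot,h)$ has a zero also form a meager set. For all other $h$ there is no solution satisfying \eqref{limits}. These $h$ are dense in the ball by Baire's theorem.
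\end{proof}

\section{Non-uniqueness of bounded solutions in the periodic channel}\label{sec-nonunique}

\begin{proof}[Proof of Theorem \ref{thm2}]
We use \eqref{aux} in $\Omega_0$ with $K=4+\Phi^2$. The proof has three steps.

\emph{Step 1. A force without convergent solutions.} Insert $u=a_\eps+v$, $v\in V(\Omega_0)$, into the left side of \eqref{aux}. This defines a smooth map from $V(\Omega_0)$ to $V(\Omega_0)^*$. By Proposition \ref{index}, its derivative is everywhere Fredholm of negative index. By Lemma \ref{transv}, with the force as the parameter, its range is meager. Fix $f\in V(\Omega_0)^*$ outside this range. By Lemma \ref{decay}, no solution with this force tends to both $U^-$ and $U^\eps$.

\emph{Step 2. A bounded solution.} We follow Ladyzhenskaya and Solonnikov \cite{LS}. Hopf's logarithmic cutoff provides $q\in C_c^\infty(0,1)$ with $\int q=\Phi$ and $(1-y)^2|q'|\le1/8$. Its support avoids the discs. By Hardy's inequality,
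\[
\int|q'w_1w_2|\,dy\le\frac14\int|\partial_yw|^2\,dy
\]
for fields $w$ vanishing on the upper wall. So the Galerkin method gives a solution $qe_1+w_N$ in $\Omega_0\cap\{|x|<N\}$, where $w_N=\np\varphi_N\in V(\Omega_0)$ is supported in $|x|\le N$.

For integers $x_0$ and $j\ge1$, let $Y(j)=\int_{|x-x_0|<j}|\nabla w_N|^2$. Test the equation with $w_\theta=\np(\theta\varphi_N)$, where $\theta$ is adapted, equals $1$ for $|x-x_0|\le j$, and vanishes for $|x-x_0|\ge j+1$. In the transport term, $\nabla w_N$ may be replaced by $\nabla(w_N-w_\theta)$. That term then involves only the two transition blocks. We obtain
\begin{equation}\label{SV}
Y(j)\le C_0j+C_0\big(Y(j+1)-Y(j)\big)^{3/2},
\end{equation}
with $C_0$ independent of $N$, $x_0$ and $j$.

Let $j_0\ge(2C_0)^{3/2}$ be an integer. Suppose that $Y(j+1)\le2C_0(j+1)$ and $Y(j)>2C_0j$ for some $j\ge j_0$. Then $Y(j+1)-Y(j)<2C_0$, and \eqref{SV} is violated. Since $Y$ is bounded, downward induction gives $Y(j_0)\le2C_0j_0$. Letting $N\to\infty$, we obtain a solution $u$ of \eqref{aux} and \eqref{BC} with $\sup_t\|u\|_{H^1(\Sigma_t)}<\infty$.

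\emph{Step 3. Its limits at infinity.} Consider translates of $u$ by integers tending to $\pm\infty$. The local norms of $f$ tend to zero, and $u\otimes u$ is locally compact in $L^2$. By the local Stokes estimates, every such sequence has a subsequence converging in $H^1_{\rm loc}$. The limits have flux $\Phi$ and uniformly bounded local $H^1$ norms.

A limit $u_-$ at $-\infty$ solves \eqref{Brinkman} in $S$ with $\kappa=K$. Let $w=u_--U^-$ and $Y(j)=\int_{|x|<j}|\nabla w|^2$. By \eqref{damped}, the term $(w\cdot\nabla U^-)\cdot w$ is absorbed by $K|w|^2$. The increments of $Y$ are bounded, so the test of Step 2 now gives
\[
Y(j)\le C\big(Y(j+1)-Y(j)\big).
\]
Unless $w=0$, this forces $Y$ to grow exponentially, whereas it grows at most linearly. Hence $u$ tends to $U^-$ at $-\infty$.

By Step 1, $u$ does not tend to $U^\eps$ at $+\infty$. So some limit $u_+$ at $+\infty$ differs from $U^\eps$. It solves \eqref{NS}--\eqref{BC} in $S_\eps$, and it is smooth and bounded by local regularity.
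\end{proof}

\appendix
\section{Some elementary lemmas}

The first lemma is a stream function version of the classical correctors in \cite{CM,Allaire}.

\begin{lemma}\label{cell}
Let $Q$ be a square of the grid and let $\eps$ be small. There is a linear map $\Pi:H^3(Q)\to H^2(Q)$ such that $\Pi\varphi=\varphi$ near $\partial Q$ and $\Pi\varphi$ is constant on the disc of $Q$, if there is one. It commutes with translations of the grid in $x$, and
\[
\|\Pi\varphi\|_{H^2(Q)}+\eps^{-1}\|\Pi\varphi-\varphi\|_{H^1(Q)}\le C\|\varphi\|_{H^3(Q)} .
\]
If $\psi\in H^2(Q)$ is constant on the disc, then
\[
\Big|\int_Q\Delta\psi\,\Delta(\Pi\varphi-\varphi)-\int_Q\kappa\nabla\psi\cdot\nabla\varphi\Big|\le C\eps\|\psi\|_{H^2(Q)}\|\varphi\|_{H^3(Q)} .
\]
The constant $C$ depends only on $\kappa$.
\end{lemma}

\begin{proof}
If $Q$ has no disc, then $\kappa\le C\eps$ on $Q$ and we take $\Pi\varphi=\varphi$. Otherwise let $r$ be the distance from the center $z$. Choose a smooth $\gamma(r)\in[0,1]$ which is supported in $(r_z,\eps/2)$, equals $1$ on $[2r_z,\eps/4]$, and satisfies $|r\gamma'|\le C$. Put
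\[
\Lambda=\int_0^\infty\gamma(s)\frac{ds}s,\qquad\tau(r)=\frac1\Lambda\int_0^r\gamma(s)\frac{ds}s,\qquad
\Pi\varphi=\varphi-(1-\tau)(\varphi-\varphi(z)).
\]
Since $\Lambda=\Lambda_z+O(1)$, \eqref{radius} gives $4\pi/\Lambda=\eps^2\kappa(z_2)+O(\eps^4)$.

Write $\varphi-\varphi(z)=\ell+\varrho$, where $\ell$ is the linear part at $z$. Let $\mathsf N=\|\varphi\|_{H^3(Q)}$. The scaled inequalities of Sobolev and Morrey give
\[
\|\nabla^2\varphi\|_{L^4(Q)}\le C\eps^{-1/2}\mathsf N,\qquad
|\varrho|+r|\nabla\varrho|\le Cr^{3/2}\eps^{-1/2}\mathsf N,\qquad
\eps|\nabla\ell|\le C\mathsf N .
\]
For $r<\eps/2$ we have $0\le1-\tau\le\Lambda^{-1}\log(\eps/r)$ and $r|\tau'|+r^2|\tau''|\le C/\Lambda$. Hence
\[
\|\Delta((1-\tau)\varrho)\|_{L^2}\le C\eps^2\mathsf N .
\]
For the linear part,
\[
\Delta((\tau-1)\ell)=\frac{2\gamma+r\gamma'}{\Lambda}\,\frac{\ell}{r^2}.
\]
The $L^2$ norm of this function is at most $C\Lambda^{-1/2}|\nabla\ell|\le C\mathsf N$. As $\Pi\varphi-\varphi$ has compact support in $Q$, the first estimate follows from Poincar\'e's inequality.

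Replacing $2\gamma+r\gamma'$ by $2$ on $(r_z,\eps/2)$ changes this function only on two dyadic annuli. The change has $L^2$ norm at most $C|\nabla\ell|/\Lambda\le C\eps\mathsf N$. Let $\mathsf m(r)$ be the mean of $\nabla\psi$ over the circle of radius $r$. A computation with the first angular Fourier mode of $\psi$ gives
\[
\int_{r_z<r<\eps/2}\Delta\psi\,\frac{\ell}{r^2}=2\pi\nabla\ell\cdot\big(\mathsf m(\eps/2)-\mathsf m(r_z)\big).
\]
Here $\mathsf m(r_z)=0$ and $|\eps^2\mathsf m(\eps/2)-\int_Q\nabla\psi|\le C\eps^2\|\nabla^2\psi\|_{L^2(Q)}$. So, up to an error of the stated size,
\[
\int_Q\Delta\psi\,\Delta(\Pi\varphi-\varphi)\approx\kappa(z_2)\nabla\ell\cdot\int_Q\nabla\psi .
\]
Finally $\|\kappa\nabla\varphi-\kappa(z_2)\nabla\ell\|_{L^2(Q)}\le C\eps\mathsf N$, which completes the proof.
\end{proof}

The next lemma is a simple case of the transversality theorems of Smale \cite{Smale} and Henry \cite{Henry}.

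\begin{lemma}\label{transv}
Let $X$ be a separable Hilbert space and $Y$ a Banach space. Let $\mathcal P$ be a separable Fr\'echet space continuously embedded in a Banach space $\mathcal P_0$. Let $F$ be a $C^1$ map from an open subset of $X\times\mathcal P_0$ to $Y$, and let $\mathcal Z\subset X\times\mathcal P$ be a set of zeros of $F$. Suppose that at each point of $\mathcal Z$:

$(1)$ the operator $D_xF$ has closed range and a kernel of finite dimension $d$;

$(2)$ the space $D_hF(\mathcal P)$ has dimension greater than $d$ modulo that range.

\noindent Then the projection of $\mathcal Z$ to $\mathcal P$ is meager.
\end{lemma}

\begin{proof}
Fix $(x_0,h_0)\in\mathcal Z$. Choose a subspace $E\subset\mathcal P$ of dimension $d+1$ on which $D_hF$ is injective modulo the range of $D_xF$. Write $x=x_0+n+x'$ with $n\in\ker D_xF$ and $x'\perp\ker D_xF$. Write $h=h_0+e+h'$ with $e\in E$ and $h'$ in a closed complement of $E$ in $\mathcal P_0$. The derivative of $F$ in $(x',e)$ is bounded below. So any two zeros in a small closed neighborhood of $(x_0,h_0)$ in $X\times\mathcal P_0$ satisfy
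\[
\|x_1'-x_2'\|+\|e_1-e_2\|\le C\big(\|n_1-n_2\|+\|h_1'-h_2'\|_{\mathcal P_0}\big).
\]
Since $n$ ranges over a bounded subset of $\R^d$, the set of $h\in\mathcal P$ belonging to these zeros is closed. It meets each translate of $E$ in a Lipschitz image of a subset of $\R^d$. Such an image has no interior in $E$, so the set is nowhere dense. By separability, countably many such neighborhoods cover $\mathcal Z$.
\end{proof}

We conclude with the two classical results used above.

\begin{theorem}[Gohberg and Krein \cite{GK}]\label{GK}
Let $H$ be a Hilbert space. Let $\mathfrak a_\pm(k)$, $k\in\R$, be norm-continuous families of invertible operators on $H$, such that $\mathfrak a_\pm(k)-1$ is compact and tends to zero in norm as $|k|\to\infty$. Let $\mathfrak a_\pm(D)$ be the multipliers acting on $e^{ikx}$ by $\mathfrak a_\pm(k)$. Then
\[
\mathfrak a_-(D)1_{\{x<0\}}+\mathfrak a_+(D)1_{\{x>0\}}
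\]
is Fredholm on $L^2(\R;H)$. Its index is $\wind\mathfrak a_+-\wind\mathfrak a_-$, where $k$ runs from $-\infty$ to $\infty$.
\end{theorem}

Up to a compact term, this operator is a direct sum of two Wiener--Hopf operators. The result is proved in \cite{GK} for matrix symbols in the Wiener algebra, and the form above follows by uniform approximation. The sign can be checked on $\mathfrak a_-=1$ and $\mathfrak a_+=(ik-1)/(ik+1)$, where both the index and the winding number equal $-1$.

\begin{theorem}[Protter \cite{Protter}]\label{UC}
Let $\phi$ be smooth in a connected open subset of $\R^2$, and suppose that locally $|\Delta^2\phi|\le C\sum_{|\alpha|\le3}|\partial^\alpha\phi|$. If $\phi$ vanishes on a nonempty open subset, then $\phi\equiv0$.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{Allaire} G. Allaire, Homogenization of the Navier--Stokes equations in open sets perforated with tiny holes. I, \emph{Arch. Rational Mech. Anal.} \textbf{113} (1991), 209--259.

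\bibitem{Amick} C. J. Amick, Steady solutions of the Navier--Stokes equations in unbounded channels and pipes, \emph{Ann. Scuola Norm. Sup. Pisa Cl. Sci.} \textbf{4} (1977), 473--513.

\bibitem{BY} H. Beir\~ao da Veiga and J. Yang, Double periodic viscous flows in infinite space-periodic pipes, arXiv:2103.05913.

\bibitem{CKL} Y. Chitour, D. Kateb and R. Long, Generic properties of the spectrum of the Stokes system with Dirichlet boundary condition in $\R^3$, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} \textbf{33} (2016), 119--167.

\bibitem{CM} D. Cioranescu and F. Murat, Un terme \'etrange venu d'ailleurs, in \emph{Nonlinear Partial Differential Equations and Their Applications, Coll\`ege de France Seminar II}, Pitman, 1982, 98--138.

\bibitem{Galdi} G. P. Galdi, \emph{An Introduction to the Mathematical Theory of the Navier--Stokes Equations: Steady-State Problems}, second edition, Springer, 2011.

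\bibitem{GGKRS} G. P. Galdi, F. Gazzola, M. V. Korobkov, X. Ren and G. Sperone, On the uniqueness and structural stability of Couette--Poiseuille flow in a channel for arbitrary values of the flux, arXiv:2602.16460.

\bibitem{GK} I. C. Gohberg and M. G. Krein, Systems of integral equations on a half line with kernels depending on the difference of arguments, \emph{Amer. Math. Soc. Transl.} (2) \textbf{14} (1960), 217--287.

\bibitem{HM} S. P. Hastings and J. B. McLeod, \emph{Classical Methods in Ordinary Differential Equations}, American Mathematical Society, 2012.

\bibitem{Henry} D. Henry, \emph{Perturbation of the Boundary in Boundary-Value Problems of Partial Differential Equations}, Cambridge University Press, 2005.

\bibitem{JLP} W. Jing, Y. Lu and C. Prange, Unified quantitative analysis of the Stokes equations in dilute perforated domains via layer potentials, arXiv:2409.16960.

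\bibitem{LS} O. A. Ladyzhenskaya and V. A. Solonnikov, Determination of solutions of boundary value problems for stationary Stokes and Navier--Stokes equations having an unbounded Dirichlet integral, \emph{Zap. Nauchn. Sem. LOMI} \textbf{96} (1980), 117--160.

\bibitem{MA} C. C. Mei and J.-L. Auriault, The effect of weak inertia on flow through a porous medium, \emph{J. Fluid Mech.} \textbf{222} (1991), 647--663.

\bibitem{NP} S. A. Nazarov and K. I. Piletskas, Behavior of solutions of Stokes and Navier--Stokes systems in domains with periodically changing cross-section, \emph{Trudy Mat. Inst. Steklov.} \textbf{159} (1983), 95--102.

\bibitem{OZ} J. H. Ortega and E. Zuazua, Generic simplicity of the eigenvalues of the Stokes system in two space dimensions, \emph{Adv. Differential Equations} \textbf{6} (2001), 987--1023.

\bibitem{Protter} M. H. Protter, Unique continuation for elliptic equations, \emph{Trans. Amer. Math. Soc.} \textbf{95} (1960), 81--91.

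\bibitem{R1} P. J. Rabier, Invertibility of the Poiseuille linearization for stationary two-dimensional channel flows: symmetric case, \emph{J. Math. Fluid Mech.} \textbf{4} (2002), 327--350.

\bibitem{R2} P. J. Rabier, Invertibility of the Poiseuille linearization for stationary two-dimensional channel flows: nonsymmetric case, \emph{J. Math. Fluid Mech.} \textbf{4} (2002), 351--373.

\bibitem{SWX1} K. Sha, Y. Wang and C. Xie, Uniqueness and uniform structural stability of Poiseuille flows with large fluxes in two-dimensional strips, arXiv:2305.14853.

\bibitem{SWX2} K. Sha, Y. Wang and C. Xie, Rigidity of Hagen--Poiseuille flows in a straight pipe, arXiv:2612.01767.

\bibitem{Smale} S. Smale, An infinite dimensional version of Sard's theorem, \emph{Amer. J. Math.} \textbf{87} (1965), 861--866.

\end{thebibliography}
\end{document}
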